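\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\L{\mathcal L}
\def\A{\mathcal A}
\def\Rel{\mathcal R}
\def\N{\mathcal N}
\def\reg{\mathrm{reg}}
\def\RS{\mathrm{RS}}
\def\Reid{\mathrm{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Analytic torsion of stratified spaces]
{Analytic torsion of stratified spaces, the Cheeger--M\"uller theorem
and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Cheeger--M\"uller theorem for compact stratified spaces of
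arbitrary depth with iterated conic metrics. If all strata have odd
dimension, the Ray--Singer metric on the determinant of $L^2$ cohomology
equals the Reidemeister metric of the intersection complex. No spectral
gap or acyclicity is required of the links. For a general space of odd
dimension, the ratio of the two metrics depends only on the germ of the
space along the closure of its even dimensional strata.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the zeta regularized determinants of Hodge Laplacians
on spaces with iterated conic singularities, and about the topology that
they encode. On a closed manifold, the analytic torsion of Ray and Singer
\cite{RS} equals the Reidemeister torsion, by the theorem of Cheeger
\cite{Ch79} and M\"uller \cite{Mu78}. We extend this theorem to
singularities of arbitrary depth.

The spectral geometry of such spaces was begun by Cheeger
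\cite{Ch80,Ch83}. In depth one, resolvent expansions and zeta functions
are available in great generality, see Br\"uning and Seeley \cite{BS} and,
for cone pseudodifferential operators, Gil and Loya \cite{GL}. In higher
depth, trace expansions were obtained under spectral conditions on the
links by Hartmann, Lesch, and Vertman \cite{HLV} and by Albin and
Gell-Redman \cite{AGR}. Besides index formulas, a main purpose of these
expansions is to define global invariants such as the torsion.

The problem of comparing the analytic torsion of a pseudomanifold with a
torsion built from intersection homology goes back to Dar \cite{Dar}.
The torsion of a cone was computed by Vertman \cite{Ve} and by Hartmann
and Spreafico \cite{HS}. Mazzeo and Vertman \cite{MV} proved metric
independence for simple edges under parity assumptions, and Lesch
\cite{Le} proved a gluing formula for cuts that avoid the singular set.
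Comparison theorems were then obtained by Ludwig \cite{Lu} for isolated
conic singularities, and by Albin, Rochon, and Sher \cite{ARS} for an odd
dimensional edge in an odd dimensional space, under an acyclicity and
spectral gap assumption on the links. Apart from quotients by finite
groups \cite{LR,Lue}, we know of no earlier identification of the
analytic torsion in depth greater than one.

We consider a compact stratified space $X$, a flat bundle $E$ on its
regular part, and an even iterated conic metric
(Definition~\ref{def:even}). Such metrics always exist and include the
usual ones of product type. The $L^2$ cohomology is the intersection
cohomology $IH^*(X;E)$. Its determinant line carries a Ray--Singer metric
and, when $E$ is unimodular, a Reidemeister metric. Our main result,
Theorem~\ref{thm:main}, states that
\[ \|\cdot\|_{\RS}=\|\cdot\|_{\Reid} \]
whenever all strata of $X$ have odd dimension. This class contains the
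link of every pure dimensional complex analytic singularity, isolated or
not, and every circle bundle over a projective variety. For trivial
coefficients the theorem says that the spectrum and the regulators
determine the alternating product of the orders of the torsion subgroups
of $IH^*(X;\Z)$. Theorem~\ref{thm:local} treats an arbitrary space of odd
dimension and localizes the ratio of the two metrics on the even
dimensional strata. We evaluate this ratio in terms of the links when
those strata are closed and have product neighborhoods, for instance
when they are points. We do not obtain a closed formula for it otherwise.

The proofs in \cite{Lu,ARS} follow the spectrum through a degeneration,
which needs a precise description of the operators near the singular
set. In higher depth the indicial roots vary along each stratum, and the
links are themselves singular. We avoid describing domains altogether.
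A change of metric leaves the operator $d$ fixed and perturbs only the
inner product. Together with scaling and finite propagation speed, this
is enough to continue the zeta functions and to see which poles can
occur. We then prove a gluing formula for cuts that \emph{cross} the
singular strata. It shows that the ratio of the two metrics is unchanged
by surgery on the deepest strata, and a bordism argument shows that the
ratio is one.

Several ideas are borrowed. The parity argument extends that of
\cite{MV}, the deformation of transmission conditions is due to Vishik
\cite{Vi} and Lesch \cite{Le}, and comparing the two torsions under
surgery is Cheeger's strategy in \cite{Ch79}. The last step is in the
spirit of the cutting and pasting of \cite{KKNO}. We use the
Cheeger--M\"uller theorem for closed manifolds.

Section~\ref{sec:spaces} introduces the spaces, the metrics, and the
$L^2$ complex. In Section~\ref{sec:zeta} we continue the zeta functions
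and study the Ray--Singer metric. Section~\ref{sec:glue} defines the
Reidemeister metric and proves the gluing formula. The comparison
theorems are proved in Section~\ref{sec:CM}.

\section{Stratified spaces, even metrics, and the $L^2$ complex}
\label{sec:spaces}

\subsection*{Stratified spaces}
We work with the smoothly stratified pseudomanifolds of
\cite[Section~2]{ALMP}, a structure carried by every Whitney stratified
pseudomanifold. Thus $X$ is a finite union of manifolds, its strata. The
regular part $X_\reg$ is open, dense, and of dimension $n$, and no
stratum has dimension $n-1$. A point of a singular stratum of dimension
$m$ has a chart
\[ U\times C(L),\qquad C(L)=([0,1)_r\times L)/(\{0\}\times L), \]
where $U\subset\R^m_y$ is a ball and the link $L$ is a compact
stratified space. On $\{r>0\}$ the chart is an isomorphism with
$U\times(0,1)\times L$. Near $\{r=0\}$, a change of charts has the form
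\begin{equation}\label{eq:trans}
 (y,r,z)\mapsto(y'(y),r,z'(y,z)),
\end{equation}
where $(y,z)\mapsto(y',z')$ is an isomorphism of stratified spaces. The
depth is zero at regular points, and otherwise exceeds the depth of the
link by one. If $X$ is compact, each stratum $S$ is the interior of a
compact manifold with corners $\widetilde S$.

A smooth function is \emph{controlled} if it depends only on $y$ near
$\{r=0\}$ in each chart. The cutoffs $\varphi(y)\eta(r)$, with $\eta=1$
near zero, give controlled partitions of unity. Patching the vector
fields $\partial_y$ with them gives the usual consequences of Thom's
isotopy lemma. A level set of a controlled function that is regular on
every stratum has a collar, and a bundle of compact stratified spaces
over a ball is trivial.

\subsection*{Even metrics}
Let $E$ be a flat complex vector bundle on $X_\reg$. In a chart it is
pulled back from $L_\reg$. Iterating the charts, we obtain coordinates
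$(y_0,r_1,y_1,\dots,r_d,y_d)$ on $X_\reg$, with $0<r_i<\varepsilon$, and
the coframe
\begin{equation}\label{eq:coframe}
 dy_0,\quad dr_1,\quad r_1\,dy_1,\quad r_1\,dr_2,\quad r_1r_2\,dy_2,
 \quad\dots,\quad r_1\cdots r_d\,dy_d .
\end{equation}

\begin{definition}\label{def:even}
A tensor on $X_\reg$, possibly with coefficients in $E$, is \emph{even}
if the following holds in all such coordinates. Its components with
respect to \eqref{eq:coframe} and a parallel frame of $E$ extend smoothly
to $|r_i|<\varepsilon$, and the extended tensor is invariant under each
reflection $r_i\mapsto-r_i$. An \emph{even metric} consists of an even
Riemannian metric and an even Hermitian metric on $E$ whose matrices
remain positive definite at $r_i=0$.
\end{definition}

The maps \eqref{eq:trans} commute with the reflections and change the
coframe by smooth matrices, so the definition is consistent. Controlled
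functions are even. Even metrics form a convex set, and they exist: patch
the local models $dy^2+dr^2+r^2g_L$. The metrics of product type,
$\pi^*g_S+dr^2+r^2g_L$, formed inductively with a family of link metrics
and a controlled connection, are even. From now on all spaces are compact
and all metrics are even. Any two of them are quasi-isometric.

\subsection*{The $L^2$ complex}
Let $\Omega(X)$ be the space of $E$-valued forms $u$ on $X_\reg$ with
$u,du\in L^2$. It is a Hilbert complex in the sense of \cite{BL}. We
write $H(X)$ for its cohomology, $d^*$ for the Hilbert space adjoint,
$D=d+d^*$, $\Delta=D^2$, and $P$ for the projection onto $\ker\Delta$.
The forms that belong locally on $X$ to $\Omega(X)$ make up a complex of
fine sheaves $\L$.

We call a Hilbert complex \emph{summable} if $\Delta$ has discrete
spectrum and the number of its eigenvalues below $\lambda$ grows at most
polynomially. For trivial coefficients the next lemma is known
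\cite{Ch80,AC}. We include a proof that covers every $E$.

\begin{lemma}\label{lem:L2}
The complex $\Omega(X)$ is summable. Let $B$ be the product of a cube and
a truncated cone, relatively compact in a chart with link $L$ of
dimension $l$. Then pullback from $L$ identifies the $L^2$ cohomology of
$B$ in degree $k$ with $H^k(L)$ if $k\le l/2$, and this cohomology
vanishes if $k>l/2$.
\end{lemma}
\begin{proof}
A complex is summable if and only if there are operators $K,R$ in some
Schatten class, with $K$ preserving the domain of $d$, such that
\begin{equation}\label{eq:homotopy}
 u=dKu+Kdu+Ru
\end{equation}
on that domain. In one direction take $K=d^*\Delta^{-1}(1-P)$ and $R=P$.
Conversely, pairing \eqref{eq:homotopy} with $u$ gives
\[ \|u\|\le\sqrt\lambda\,(\|Ku\|+\|K^*u\|)+\|Ru\| \]
on the spectral subspace $\{\Delta\le\lambda\}$, which bounds its
dimension polynomially.

Condition \eqref{eq:homotopy} is invariant under quasi-isometry. It is
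also local. If $K_i,R_i$ are given on the sets of a finite cover, and
$\chi_i$ is a subordinate controlled partition of unity, take
$K=\sum\chi_iK_i$ and $R=\sum(\chi_iR_i-d\chi_i\wedge K_i)$. It thus
suffices to treat $B$ with the model metric. The complex of $B$ is the
tensor product of those of the cube and the cone, as one sees by
expanding in eigenforms of the cube. So we may take $B=C(L)$, and by
induction on the depth we may assume that $\Omega(L)$ is summable.

The complex $\Omega(L)$ is an orthogonal sum of lines, spanned by harmonic
forms, and of planes, spanned by $\phi$ and $d\phi$ with
$d^*d\phi=\mu^2\phi$, $\mu>0$. These eigenforms lie in the domain of
$d^*$, the closure of the formal adjoint, so they can be used as test
forms. Hence the complex of the cone splits accordingly.

A harmonic $k$-form contributes the complex $a\mapsto a'$ in
$L^2((0,1),r^w dr)$, where $w=l-2k$. If $w\ge0$, the constants form its
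cohomology, and $b\mapsto-\int_r^1b$ is a Hilbert--Schmidt right inverse.
If $w\le-1$, it is acyclic, with Hilbert--Schmidt inverse
$b\mapsto\int_0^rb$.

A plane with $\deg\phi=k$ contributes a complex in degrees $k,k+1,k+2$.
It is acyclic, since $d\phi\mapsto\phi$ induces a bounded contraction.
Its spectrum is therefore determined by degrees $k$ and $k+2$. There,
after applying the Hodge star in degree $k+2$, the quadratic form is
\[ \int_0^1\big(|a'|^2+\mu^2r^{-2}|a|^2\big)\,r^v\,dr
   \quad\text{on a subspace of }L^2(r^vdr), \]
with $v=w$ or $v=2-w$. It is bounded below by $\mu^2$. As $\mu$ is bounded
away from zero, it also dominates $c\int|b'|^2dr$, where $b=r^{v/2}a$
and $c>0$ is uniform. So the plane contributes at most $C(1+\sqrt\lambda)$
eigenvalues below $\lambda$, and none if $\mu^2>\lambda$. Summing over
the planes proves the lemma.
\end{proof}

Consequently the cohomology sheaves $\mathcal H^k$ of $\L$ are locally
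constant of finite rank on each stratum. By the axioms of \cite{GM},
$\L$ is the intersection complex of $E$ for the upper middle perversity,
and $H(X)=IH^*(X;E)$.

Fix an even Schwartz function $f$ with $f(0)=1$ whose Fourier transform
is supported in $[-1,1]$. Functions with bounded gradient preserve the
domain of $D$, so $e^{itD}$ has propagation speed one. Hence for a
bounded bundle endomorphism $a$, the trace of $af(tD)$ depends only on
the $t$-neighborhood of $\supp a$. We refer to this as \emph{locality}.

\begin{lemma}\label{lem:smooth}
Let $\langle B_p\,\cdot,\cdot\rangle$ be a family of equivalent inner
products on a summable complex, with $B_p$ smooth in the operator norm.
Then $f(tD_p)$ is a smooth function of $p$ and $t>0$ in the trace norm.
\end{lemma}
\begin{proof}
We have
\[ G_p:=(1+\Delta_p)^{-1}=(1+d_p^*d)^{-1}+(1+dd_p^*)^{-1}-1. \]
Applied to $w$, the two resolvents on the right give $u_1$ and $w-du_2$,
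where $u_1$ and $u_2$ solve
\[ \langle B_pu,v\rangle+\langle B_pdu,dv\rangle=\langle B_pw,v\rangle,
   \quad\text{respectively}\quad=\langle B_pw,dv\rangle, \]
for all $v$ in the fixed domain of $d$. So $G_p$ is smooth in the operator
norm. It becomes selfadjoint after conjugation by $B_p^{1/2}$. It is
locally bounded in a Schatten class, because the min-max principle shows
that the nonzero eigenvalues change by bounded factors.

Now $f(tD_p)=F_t(G_p)$, where $F_t$ is smooth on $[0,1]$ and flat at
zero. For any $M$, write this as $G_p^M\widetilde F_t(G_p)$. The last
factor is smooth in the operator norm, by Fourier inversion and Duhamel's
formula. A derivative or difference quotient of order $k$ leaves at least
$M-k$ factors $G_p$ untouched, and for large $M$ their product is
controlled in the trace norm.
\end{proof}

\section{Zeta functions and the Ray--Singer metric}
\label{sec:zeta}

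We write $\Str=\sum_k(-1)^k\Tr|_{k\text{-forms}}$. For a bounded, degree
preserving operator $a$, and $\Re s,\Re\sigma$ large, let
\[ Z_a(s)=\Str\big(a\Delta^{-s}(1-P)\big),\qquad
   I_a(\sigma)=\int_0^{t_0}t^{\sigma-1}\Str\big(af(tD)\big)\,dt. \]
Changing $t_0>0$ changes $I_a$ by an entire function. The Mellin transform
$M_f(\sigma)=\int_0^\infty x^{\sigma-1}f(x)\,dx$ is meromorphic, with
$M_f(\sigma)=1/\sigma+O(1)$ at zero, and
\begin{equation}\label{eq:mellin}
 M_f(2s)\,Z_a(s)=I_a(2s)-\frac{\Str(aP)}{2s}+\text{entire function}.
\end{equation}

\subsection*{Meromorphic continuation}
We need a continuation with parameters that keeps track of parity.

\begin{proposition}\label{prop:mero}
Let $g_p$ be even metrics and let $a_p$ be even, degree preserving
endomorphisms, depending smoothly on a parameter $p$. For $\Re\sigma$
large, the integral $I_{a_p}(\sigma)$ converges absolutely together with
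its $p$-derivatives. It extends to a meromorphic function on $\C$ with
values in smooth functions of $p$. If the $a_p$ are supported in an open
set that meets only strata of odd dimension, then every pole is an odd
integer.
\end{proposition}
\begin{proof}
We argue by induction on the depth, and omit $p$, which stays in a compact
set. By a partition of unity, assume that $a$ is supported in
$\{r\le\rho_0\}$ in a chart $U\times C(L)$, with $\rho_0$ small and
$\dim U=m$. For the last assertion we take the chart inside the given open
set.

For $y_0\in U$ and $0<|\rho|\le\rho_0$ let
\[ \Phi(y,r,z)=(y_0+\rho y,|\rho|r,z),\qquad
   g_{y_0,\rho}=\rho^{-2}\Phi^*g,\qquad a_{y_0,\rho}=\Phi^*a, \]
on $\{|y|\le3,\ r\le3\}$. The Hermitian metric is pulled back without
the factor $\rho^{-2}$. Under $\Phi$, the operator $|\rho|D$ corresponds
unitarily to the operator $D_{y_0,\rho}$ of $g_{y_0,\rho}$.

By evenness we may replace $|\rho|$ by $\rho$ in $\Phi$. Then
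$\rho^{-1}\Phi^*$ preserves the coframe \eqref{eq:coframe}, so the
matrices of $g_{y_0,\rho}$ and $a_{y_0,\rho}$ are those of $g$ and $a$
evaluated at $(y_0+\rho y,\rho r,z)$. These families are therefore even,
and smooth in $\rho$ across $\rho=0$. Moreover, changing the sign of
$\rho$ amounts to pulling back by $y\mapsto-y$.

Choose $\varphi\in C_c^\infty(\{|y|<1\})$ with $\varphi(-y)=\varphi(y)$ and
$\int\varphi=1$. Choose a smooth $\eta$ with $\eta=1$ on $[0,1]$ and
$\eta=0$ on $[2,\infty)$, and put $\eta_1=-r\eta'$. Define
\begin{align*}
 G_0(y_0,\rho)&=\Str\big(\varphi(y)\eta(r)\,a_{y_0,\rho}\,
   f(\tau_0D_{y_0,\rho})\big),\\
 G_1(\tau,y_0,\rho)&=\Str\big(\varphi(y)\eta_1(r)\,a_{y_0,\rho}\,
   f(\tau D_{y_0,\rho})\big),\qquad 0<\tau\le\tau_0 .
\end{align*}
If $\tau_0$ is small, locality allows us to compute these traces on fixed
compact spaces, after patching $g_{y_0,\rho}$ with a fixed metric away
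from the supports. For $G_0$ we use the product of an $m$-torus with the
suspension of $L$. For $G_1$ we use the product of an $(m+1)$-torus with
$L$, which has smaller depth than $X$. Both functions are even in $\rho$.
Lemma~\ref{lem:smooth} shows that $G_0$ is smooth, and the induction
hypothesis applies to
\[ \widetilde G_1(\sigma,y_0,\rho)
   =\int_0^{\tau_0}\tau^{\sigma-1}G_1(\tau,y_0,\rho)\,d\tau . \]

For $0<\rho_1\le\rho_0$ we have, on $\supp a$,
\[ 1=\eta\Big(\frac r{\rho_1}\Big)
   +\int_{\rho_1}^{\rho_0}\eta_1\Big(\frac r\rho\Big)\frac{d\rho}\rho,
   \qquad 1=\int\rho^{-m}\varphi\Big(\frac{y-y_0}\rho\Big)dy_0 . \]
Inserting these identities with $\rho_1=t/\tau_0$ gives
\[ \Str\big(af(tD)\big)=\int\Big[\rho_1^{-m}G_0(y_0,\rho_1)
   +\int_{\rho_1}^{\rho_0}\rho^{-m}G_1(t/\rho,y_0,\rho)\frac{d\rho}\rho
   \Big]dy_0 . \]
With $t_0=\tau_0\rho_0$ it follows that
\[ I_a(\sigma)=\int_0^{\rho_0}\rho^{\sigma-m-1}\int
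   \big[\tau_0^\sigma G_0(y_0,\rho)+\widetilde G_1(\sigma,y_0,\rho)\big]
   dy_0\,d\rho . \]
The inner integral is meromorphic in $\sigma$, with values in smooth
\emph{even} functions of $\rho$. Taylor's formula at $\rho=0$ continues
$I_a$ to $\C$, and the only new poles are at $\sigma=m-2j$, $j\ge0$.
In the situation of the last assertion $m$ is odd, and so are the
dimensions of all strata of the space used for $G_1$.

Near a regular point the same argument applies with $m=n$, without the
variable $r$ and without $G_1$. This also starts the induction.
\end{proof}

\subsection*{The Ray--Singer metric}
For a finite dimensional graded space $V$, put
$\det V=\bigotimes_k(\Lambda^{\mathrm{top}}V^k)^{(-1)^k}$. Harmonic forms
give a metric $|\cdot|$ on $\det H(X)$. Let $\N$ be multiplication by the
degree, and let
\[ \zeta(s)=-Z_{\N}(s)=\sum_k(-1)^k\sum_{0\ne\lambda\in
   \operatorname{spec}(d_k^*d_k)}\lambda^{-s}. \]
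It is meromorphic by Proposition~\ref{prop:mero} and \eqref{eq:mellin},
and regular at zero if all strata have odd dimension. In general,
$\zeta'(0)$ denotes the coefficient of $s$ in its Laurent series.

\begin{definition}
The \emph{Ray--Singer metric} on $\det H(X)$ is given by
$\|\cdot\|_\RS^2=|\cdot|^2\exp\zeta'(0)$.
\end{definition}

We use the same definition for any summable complex whose zeta function
extends meromorphically. Let $V$ be the subcomplex spanned by the
eigenforms with eigenvalue at most $\Lambda$. Under the canonical
isomorphism $\det V\cong\det H$,
\begin{equation}\label{eq:split}
 \|\cdot\|^2_\RS=|\cdot|^2_{\det V}\,\exp\zeta_{>\Lambda}'(0),
\end{equation}
where $\zeta_{>\Lambda}$ involves only the remaining eigenvalues.

\begin{lemma}\label{lem:var}
In Lemma~\ref{lem:smooth}, let $B_p$ be real analytic in $p\in\R$, and let
$\beta_p=B_p^{-1}\partial_pB_p$. Suppose that $\zeta$ extends
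meromorphically for some $p$. Suppose also that $I_{\beta_p}$ extends
meromorphically, continuously in $p$, with at most a simple pole at zero,
of residue $A(p)$. Then
\[ \partial_p\log\|\cdot\|^2_{\RS,p}=A(p). \]
\end{lemma}
\begin{proof}
The nonzero eigenvalues of $d_k^*d_k$ lie on analytic branches, with
analytic unit eigenforms $u$. Differentiating the Rayleigh quotient gives
\[ \partial_p\lambda=\lambda\big(\langle\beta v,v\rangle_p
   -\langle\beta u,u\rangle_p\big),\qquad v=\lambda^{-1/2}du . \]
Hence $\partial_p\zeta(s)=sZ_\beta(s)$ for large $\Re s$. Integrate in $p$
and continue in $s$. By \eqref{eq:mellin}, $Z_\beta$ is regular at zero
with value $A-\Str(\beta P)$, so
$\partial_p\zeta'(0)=A-\Str(\beta P)$. Since a harmonic form minimizes the
norm in its class, $\partial_p\log|\cdot|^2=\Str(\beta P)$.
\end{proof}

Let $X_{\mathrm{ev}}$ be the closure of the union of the even dimensional
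strata.

\begin{corollary}\label{cor:indep}
Two even metrics that agree near $X_{\mathrm{ev}}$ have the same
Ray--Singer metric. In particular, $\|\cdot\|_\RS$ does not depend on the
metric if all strata have odd dimension.
\end{corollary}
\begin{proof}
Join the metrics by a line segment. Then $\beta_p$ is an even endomorphism
supported in $X\setminus X_{\mathrm{ev}}$. By Proposition~\ref{prop:mero},
$I_{\beta_p}$ has no pole at zero.
\end{proof}

\section{The Reidemeister metric and a gluing formula}
\label{sec:glue}

\subsection*{The Reidemeister metric}
On each stratum $S$, the lines
$\det\L_x=\bigotimes_k(\det\mathcal H^k_x)^{(-1)^k}$ form a flat line
bundle. Over $X_\reg$ it is $\det E$.

\begin{definition}
A \emph{normalization} is a choice of a flat metric on each of these line
bundles. We call $E$ \emph{unimodular} if a normalization exists.
\end{definition}

\begin{lemma}\label{lem:unimod}
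The bundle $E$ is unimodular in each of the following cases.
\begin{enumerate}
\item $E$ is the complexification of a local system of lattices.
\item $E$ extends to a local system on $X$ and $\det E$ is unitary there.
\item $E$ is unitary, $X_\reg$ is orientable, and all strata have odd
dimension.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) the monodromy preserves a lattice in each $\mathcal H^k_x$. Case
(2) follows from (1), since $\L$ is then the tensor product of $E$ with
the untwisted complex.

In (3), the monodromy along a loop in a singular stratum is induced by an
automorphism of the link $L$ and its unitary bundle. All strata of $L$
have odd dimension. By Corollary~\ref{cor:indep}, the automorphism acts on
$\det H(L)$ with modulus one. Poincar\'e duality \cite{GM} pairs $H^k(L)$
with the conjugate of $H^{l-k}(L)$, and $l$ is odd. So the degrees below
and above $l/2$ contribute the same modulus, which must be one. Now use
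Lemma~\ref{lem:L2}.
\end{proof}

Fix a normalization. Filter $X$ by its strata, filter $\L|_S$ by its
truncations, and choose a smooth triangulation of each $\widetilde S$. The
determinant isomorphisms of \cite{KM} give, up to sign,
\begin{equation}\label{eq:Reid}
 \det H(X)\cong\bigotimes_{S,k}\big(\det H_c(S;\mathcal H^k)\big)^{(-1)^k}
 \cong\bigotimes_S\ \bigotimes_{\sigma\not\subset\partial\widetilde S}
 (\det\L_\sigma)^{(-1)^{\dim\sigma}},
\end{equation}
where $\sigma$ runs over simplices.

\begin{definition}
The \emph{Reidemeister metric} $\|\cdot\|_\Reid$ is the metric induced by
\eqref{eq:Reid}. The \emph{defect} of $X$ is the number
$\delta(X)=\log\big(\|\cdot\|_\RS^2/\|\cdot\|_\Reid^2\big)$.
\end{definition}

The Reidemeister metric does not depend on the triangulations, by the
invariance of torsion under subdivision \cite{Mi}. If $E$ is acyclic on
all links, it is the classical metric of the pair
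$(\widetilde X_\reg,\partial\widetilde X_\reg)$.

We use the Cheeger--M\"uller theorem in the form given by M\"uller
\cite{Mu93} and by Bismut and Zhang \cite{BZ}: \emph{for a closed manifold
$M$, one has $\delta(M)=0$ if $\dim M$ is odd and $E$ is unimodular, and
also if $E$ is the trivial line bundle with its flat metric.} Euler
characteristics below are those of $L^2$ cohomology, with coefficients
where present.

\begin{lemma}\label{lem:product}
Let $M$ be a closed manifold and $F$ a compact stratified space. Give
$M\times F$ the product metric, and the bundle and normalization pulled
back from $F$. Then $\delta(M\times F)=\chi(M)\,\delta(F)$.
\end{lemma}
\begin{proof}
The complex of $M\times F$ is the tensor product of the two complexes.
Computing $\Str(\N e^{-t\Delta})$ gives
$\zeta_{M\times F}=\chi(F)\zeta_M+\chi(M)\zeta_F$. So the K\"unneth
isomorphism
\[ \det H(M\times F)\cong(\det H(M))^{\chi(F)}\otimes(\det H(F))^{\chi(M)} \]
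preserves Ray--Singer metrics. It also preserves Reidemeister metrics,
which can be computed from product cells. Finally, $\delta(M)=0$.
\end{proof}

\subsection*{Gluing}
Suppose that $X=X_1\cup_\Sigma X_2$, where $\Sigma$ is a stratified
hypersurface with a collar $(-\varepsilon,\varepsilon)_x\times\Sigma$ on
which the metrics are products. Let $\widehat X_i=X_i\cup_\Sigma X_i$ be
the doubles. They inherit metrics, bundles, and normalizations. The next
theorem holds in every dimension, and $\Sigma$ may meet any stratum of
positive dimension.

\begin{theorem}\label{thm:glue}
We have $2\delta(X)=\delta(\widehat X_1)+\delta(\widehat X_2)$.
\end{theorem}
\begin{proof}
Let $\A_i$ be the complex of forms on the interior of $X_i$ with
$u,du\in L^2$. Let $\Rel_i\subset\A_i$ consist of those whose extension by
zero lies in $\Omega(X)$. Let $\iota$ be the reflection $x\mapsto-x$ of the
collar. The extension of $u\in\A_i$ by $\iota^*u$ has its differential in
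$L^2$ across $\Sigma$. This is clear for forms that are smooth in $x$, and
follows in general by translating and mollifying in $x$. We therefore have
an exact sequence
\begin{equation}\label{eq:ses}
 0\to\Rel_2\to\Omega(X)\to\A_1\to0 .
\end{equation}
Put $\ell=\det H(\A_1)\otimes\det H(\Rel_2)$.

\smallskip
{\sc Step 1:} We deform the transmission condition. For
$0\le\theta\le\pi/4$ let
\[ \Omega_\theta=\{(u_1,u_2)\in\A_1\oplus\A_2:\
   (\sin\theta\,u_1,\cos\theta\,u_2)\in\Omega(X)\}, \]
with the $L^2$ inner product. Then $\Omega_{\pi/4}=\Omega(X)$ and
$\Omega_0=\A_1\oplus\Rel_2$.

Fold the collar, so that $(\iota^*u_1,u_2)$ becomes a $\C^2$-valued form on
the half collar in $X_2$. Its component along $(\cos\theta,\sin\theta)$ is
unrestricted at $\Sigma$, as in $\A_2$. The orthogonal component
satisfies the condition defining $\Rel_2$.

Let $\psi(x)$ be a cutoff on the half collar, equal to one near $\Sigma$.
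Rotation of $\C^2$ by the angle $\theta\psi(x)$ is a unitary map from
$\Omega_0$ onto $\Omega_\theta$. It conjugates $D_\theta$ to $D_0+\theta Q$
with $Q$ bounded and selfadjoint. Hence all the $\Omega_\theta$ are
summable, and $D_\theta$ is norm resolvent continuous.

Locality and the folded description give two facts for all small $t$,
uniformly in $\theta$. First, $\Str(\N f(tD_\theta))$ does not depend on
$\theta$, since near $\Sigma$ each of the two boundary conditions occurs
once. In particular, all the zeta functions extend meromorphically.
Second, if $1_{X_1}$ is the characteristic function of $X_1$, then
\begin{equation}\label{eq:local}
\begin{split}
 \Str\big(1_{X_1}f(tD_\theta)\big)
 &=\cos^2\theta\,\Str f(tD_{\A_1})+\sin^2\theta\,\Str f(tD_{\Rel_1})\\
 &=\cos^2\theta\,\chi(\A_1)+\sin^2\theta\,\chi(\Rel_1).
\end{split}
\end{equation}

\smallskip
{\sc Step 2:} For every $\theta$ there is an exact sequence
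$0\to\Rel_2\to\Omega_\theta\to\A_1\to0$. It identifies
$\det H(\Omega_\theta)$ with $\ell$, and we write $\|\cdot\|_\theta$ for
the resulting Ray--Singer metric on $\ell$.

For $\theta>0$, the map $(u_1,u_2)\mapsto(\tan\theta\,u_1,u_2)$ is an
isomorphism onto $\Omega(X)$. It acts on $\ell$ as multiplication by
$(\tan\theta)^{\chi(\A_1)}$. It carries the inner product to
$\cot^2\theta\,\|u_1\|^2+\|u_2\|^2$, for which
$\beta=-2(\sin\theta\cos\theta)^{-1}1_{X_1}$. Lemma~\ref{lem:var} and
\eqref{eq:local} give
\begin{equation}\label{eq:deriv}
\begin{split}
 \partial_\theta\log\|\cdot\|_\theta^2
 &=\frac{2}{\sin\theta\cos\theta}\big(\chi(\A_1)-\cos^2\theta\,\chi(\A_1)
   -\sin^2\theta\,\chi(\Rel_1)\big)\\
 &=2\tan\theta\,\big(\chi(\A_1)-\chi(\Rel_1)\big).
\end{split}
\end{equation}

\smallskip
{\sc Step 3:} We show that $\|\cdot\|_\theta$ is continuous at $\theta=0$,
where the cohomology may jump. Choose $\Lambda>0$ below the first nonzero
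eigenvalue of $\Delta_0$, and use \eqref{eq:split}. For small $\theta$ the
subcomplexes $V_\theta$ have constant dimension and vary continuously.

The number $\zeta'_{>\Lambda}(0)$ is continuous in $\theta$. Indeed, in the
Mellin integral for $\zeta_{>\Lambda}$, the contribution of $t\le t_0$ is
independent of $\theta$ by Step 1, except for the finitely many terms
coming from $V_\theta$. Those terms, and the contribution of $t\ge t_0$,
are continuous.

It remains to see that the isomorphism $\ell\cong\det V_\theta$ is
continuous. Let $W$ be the space of harmonic elements $(h_1,h_2)$ of
$\A_1\oplus\Rel_2$. Let $P_2$ be the harmonic projection of $\Rel_2$, and
$K_2=d^*\Delta^{-1}(1-P_2)$ its Green homotopy. The form
$Ch_1=d\psi\wedge\iota^*h_1$ is closed and lies in $\Rel_2$, so
$Ch_1=dK_2Ch_1+P_2Ch_1$. Give $W$ the differential
$(h_1,h_2)\mapsto(0,\tan\theta\,P_2Ch_1)$. Then
\[ (h_1,h_2)\mapsto\big(h_1,\ h_2+\tan\theta\,
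   (\psi\,\iota^*h_1-K_2Ch_1)\big) \]
is a chain map $W\to\Omega_\theta$. It induces the identity on $H(\Rel_2)$
and on $H(\A_1)$. So it is a quasi-isomorphism, and its determinant is the
identification $\ell=\det W\cong\det H(\Omega_\theta)$.

Composing with the spectral projection gives a continuous family of
quasi-isomorphisms $W\to V_\theta$ of finite dimensional complexes. Their
determinants are continuous, being the torsions of the acyclic mapping
cones. Thus we may integrate \eqref{eq:deriv} from $0$ to $\pi/4$:
\begin{equation}\label{eq:RSglue}
 \|\cdot\|_{\pi/4}^2=2^{\chi(\A_1)-\chi(\Rel_1)}\,\|\cdot\|_0^2 .
\end{equation}

\smallskip
{\sc Step 4:} Apply Lemma~\ref{lem:L2} to cubes and half cubes centered on
$\Sigma$. It shows that $\A_i$ computes the hypercohomology of $\L$ on
$X_i$, and that $\Rel_i$ computes its hypercohomology with compact supports
on $X_i\setminus\Sigma$. Under these identifications \eqref{eq:ses} gives
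the long exact sequence of the closed set $X_1$, and
$\chi(\A_i)-\chi(\Rel_i)=\chi(\Sigma)$.

Choose the triangulations in \eqref{eq:Reid} compatible with $\Sigma$. The
simplices in $X_i$, respectively those in $X_i$ but not in $\Sigma$,
define Reidemeister metrics for $\A_i$ and $\Rel_i$ that depend only on
$X_i$. The isomorphism $\det H(X)\cong\ell$ preserves Reidemeister
metrics, because both sides come from the same simplices. So
\eqref{eq:RSglue} becomes
\[ \delta(X)=\delta(\A_1\oplus\Rel_2)+\chi(\Sigma)\log2 . \]
The same formula holds with the indices exchanged. Applied to the doubles,
it gives $\delta(\widehat X_i)=\delta(\A_i\oplus\Rel_i)+\chi(\Sigma)\log2$.
The defect is additive under direct sums, and the theorem follows by
regrouping $\A_1\oplus\Rel_2\oplus\A_2\oplus\Rel_1$.
\end{proof}

\section{The Cheeger--M\"uller theorem}
\label{sec:CM}

\subsection*{Strata of odd dimension}
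If all strata have odd dimension, the defect is independent of the metric
by Corollary~\ref{cor:indep}. We may then apply Theorem~\ref{thm:glue} to
any collared hypersurface, by choosing a metric that is a product on the
collar.

\begin{lemma}\label{lem:bundle}
Let $X\to Y$ be a bundle of compact stratified spaces over a closed
connected manifold of odd dimension, and suppose that all strata of $X$
have odd dimension. Then $\delta(X)=0$ for every unimodular $E$ and every
normalization.
\end{lemma}
\begin{proof}
Let $m=\dim Y$ and let $F$ be the fiber. For a closed $m$-manifold $M$
with a smooth map to $Y$, let $e(M)$ be the defect of the pullback of $X$
to $M$, with the pulled back bundle and normalization.

Choose a Morse function on $Y\times[0,1]$ with distinct critical values,
whose top level set is the boundary. Its regular level sets map to $Y$,
and they pass from the empty set to $Y\sqcup Y$ by surgeries. At a
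critical point of index $j$, a level set $M$ is replaced by $M'$, where
\[ M=A\cup(S^{j-1}\times D^{m+1-j}),\qquad M'=A\cup(D^j\times S^{m-j}), \]
and $S^{-1}=\varnothing$. The map to $Y$ extends over the handle
$D^j\times D^{m+1-j}$. Over this ball the pullback of $X$ is a product with
$F$, and the flat bundle and normalization are pulled back from $F$.

Apply Theorem~\ref{thm:glue} over $M$ and over $M'$, and subtract. The
double of the part over $A$ cancels, and we obtain
\[ 2e(M')-2e(M)=\delta(S^j\times S^{m-j}\times F)
   -\delta(S^{j-1}\times S^{m+1-j}\times F). \]
Both products of spheres have odd dimension $m$, hence Euler
characteristic zero. By Lemma~\ref{lem:product} the right side vanishes.
Therefore $2\delta(X)=e(Y\sqcup Y)=e(\varnothing)=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a compact stratified space of arbitrary depth, all of whose
strata have odd dimension. Let $E$ be a unimodular flat bundle on
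$X_\reg$. Then, for every even metric and every normalization,
\[ \|\cdot\|_\RS=\|\cdot\|_\Reid\quad\text{on }\det IH^*(X;E). \]
\end{theorem}
\begin{proof}
In depth zero this is the Cheeger--M\"uller theorem. Suppose that $X$ has
depth $d>0$. The points of depth $d$ form a disjoint union $Y$ of closed
manifolds of odd dimension. By \eqref{eq:trans}, for small $\varepsilon$
the set $X_1=\{r\le\varepsilon\}$ is a bundle of cones over $Y$, and its
boundary is collared by $r$. Let $X_2$ be the closure of its complement.

All strata of both doubles have odd dimension. The space $\widehat X_1$ is
a bundle over $Y$ whose fibers are the suspensions of the links, so
$\delta(\widehat X_1)=0$ by Lemma~\ref{lem:bundle}. The space
$\widehat X_2$ has depth less than $d$, so $\delta(\widehat X_2)=0$ by
induction. Theorem~\ref{thm:glue} gives $\delta(X)=0$.
\end{proof}

By Lemma~\ref{lem:unimod}, the theorem applies to every unitary flat
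bundle on the regular part of an orientable $X$. It also shows that the
Reidemeister metric of such a space does not depend on the normalization.

For trivial coefficients, let $IH^k(X;\Z)$ be the hypercohomology of
Deligne's complex with integer coefficients. Let $R_k$ be the covolume of
its free part in the space of real $L^2$ harmonic $k$-forms, and let
$\det'\Delta_k$ be the zeta regularized product of the nonzero
eigenvalues on $k$-forms. It is defined because, by
Proposition~\ref{prop:mero}, the zeta function of each $\Delta_k$ is
regular at zero.

\begin{corollary}
If all strata of $X$ have odd dimension, then for every even metric
\[ \prod_k\big({\det}'\Delta_k\big)^{(-1)^kk/2}
   =\prod_k\bigg(\frac{\#\,IH^k(X;\Z)_{\mathrm{tors}}}{R_k}\big.\bigg)^{(-1)^k}. \]
\end{corollary}
\begin{proof}
The left side is $\exp(\zeta'(0)/2)$. The stalks of the integral complex
are perfect complexes of abelian groups. Normalize $\det\L_x$ so that a
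generator of their determinant has norm one. Every isomorphism in
\eqref{eq:Reid} is then defined over $\Z$. Hence the element of $\det H(X)$
given by bases of the free parts has Reidemeister norm
$\prod_k(\#\,IH^k(X;\Z)_{\mathrm{tors}})^{(-1)^k}$. Its Ray--Singer norm is
$\exp(\zeta'(0)/2)\prod_kR_k^{(-1)^k}$.
\end{proof}

\subsection*{Strata of even dimension}
We now allow arbitrary strata, with no Witt condition. Already for an
isolated cone there is a correction term coming from the link \cite{Lu}.
The next theorem shows that all corrections come from $X_{\mathrm{ev}}$.

\begin{theorem}\label{thm:local}
Let $X$ be a compact stratified space of odd dimension, with an even
metric, a unimodular flat bundle, and a normalization. Then $\delta(X)$
depends only on the restriction of these data to an arbitrarily small
neighborhood of $X_{\mathrm{ev}}$.
\end{theorem}
\begin{proof}
Choose a controlled function that vanishes near $X_{\mathrm{ev}}$ and
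equals one outside a compact subset of the given neighborhood. A regular
value in $(0,1)$ cuts $X$ along a collared hypersurface $\Sigma$ disjoint
from $X_{\mathrm{ev}}$. Let $X_1$ be the part containing $X_{\mathrm{ev}}$.
By Corollary~\ref{cor:indep}, we can make the metric a product near
$\Sigma$ without changing $\delta(X)$.

All strata of $\widehat X_2$ have odd dimension, so
$\delta(\widehat X_2)=0$ by Theorem~\ref{thm:main}. Theorem~\ref{thm:glue}
now gives
\begin{equation}\label{eq:half}
 \delta(X)=\tfrac12\,\delta(\widehat X_1),
\end{equation}
and $\widehat X_1$ is constructed from the given neighborhood alone.
\end{proof}

For a link $L$ of even dimension with only even dimensional strata, let
$S(L)$ be its suspension, with any even metric that is exactly conic near
the two vertices. By Corollary~\ref{cor:indep}, the number
$c(L)=\frac12\delta(S(L))$ depends only on $L$, with its metric and bundle,
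and on the normalization of the cone over $L$.

\begin{corollary}
Suppose that $\dim X$ is odd and that $X_{\mathrm{ev}}$ is a disjoint union
of closed strata $Y_i$. Suppose that a neighborhood of $Y_i$ is isometric
to a neighborhood of $Y_i$ in $Y_i\times C(L_i)$, with bundle and
normalization pulled back from the exact cone $C(L_i)$. Then
\[ \log\frac{\|\cdot\|_\RS^2}{\|\cdot\|_\Reid^2}=\sum_i\chi(Y_i)\,c(L_i). \]
\end{corollary}
\begin{proof}
Take $X_1=\{r\le\varepsilon\}$ in \eqref{eq:half}. Then $\widehat X_1$ is
the disjoint union of the products $Y_i\times S(L_i)$, and
Lemma~\ref{lem:product} applies.
\end{proof}

In dimension three the only even dimensional strata are points. The
corollary therefore applies to every compact stratified $3$-space whose
even metric is exactly conic at the vertices, whatever its singular graph
and cone angles.

\end{document}
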